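\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\vspace{5pt}\noindent\underline{#1}:}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title[Resolution into lumps for the KPI equation]{On the propagation of mass and the resolution into lumps of solutions of the Kadomtsev--Petviashvili (KPI) equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of finite energy solutions of the KPI equation on $\R^2$ in the parabolic region where its solitary waves travel. No smallness or spatial decay is assumed. In that region the mass of every solution concentrates along a discrete set of rays, in quantized amounts given by the zeros of a determinant attached to the datum. For a dense $G_\delta$ set of data in the energy space, the solution converges there, strongly in $L^2$, to a sum of lumps. The lump and the multi-lumps with distinct velocities are asymptotically stable.
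\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real valued solutions of the initial value problem (IVP)
\begin{equation}\label{KP}
\begin{cases}
\p_tu+\p_x^3u+3\alpha\,\p_x^{-1}\p_y^2u+6u\,\p_xu=0,\qquad (x,y)\in\R^2,\ t\in\R,\ \alpha=-1,\\
u(0,x,y)=u_0(x,y).
\end{cases}
\end{equation}
We write $z=(x,y)$, $\zeta=(\xi,\eta)$ for the dual variable, and $\|\cdot\|$ for the norm of $L^2(\R^2)$. The operator $\p_x^{-1}$ has symbol $(i\xi)^{-1}$. The cases $\alpha=-1$ (KPI) and $\alpha=1$ (KPII) were introduced in \cite{KP} to describe long waves with a weak dependence on the transverse variable.

For KPII, Isaza, Linares and Ponce \cite{ILP} showed that regularity of the datum on a half-plane $x>x_0$ travels to the left with infinite speed. Their proof rests on higher order versions of Kato's identity \cite{Ka},
\begin{equation}\label{kato}
\frac{d}{dt}\int u^2\chi(x)+3\int\big((\p_xu)^2+\alpha(\p_x^{-1}\p_yu)^2\big)\chi'=\int u^2\chi'''+4\int u^3\chi'.
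\end{equation}
The one-sided propagation expressed by \eqref{kato} is also what separates solitons from radiation in the work of Martel and Merle \cite{MM} on KdV type equations.

For KPI the quadratic form in \eqref{kato} is indefinite. There is a geometric reason for this. The group velocities of the linear equation fill the exterior of the parabolic region
$$
\Pi=\{(x,y): x>y^2/12\},
$$
so they lie in no half-plane. On the other hand KPI, unlike KPII, has localized solitary waves. These are the lumps \cite{MZ}
$$
Q_k(z)=2\p_x^2\log\Big(|x+2ky|^2+\frac1{4(\im k)^2}\Big),\qquad k\in\C_+=\{\im k>0\}.
$$
The function $Q_k(z-tV(k))$ solves the equation in \eqref{KP}, where
$$
V(k)=(12|k|^2,\,-12\re k),\qquad\text{and}\qquad \|Q_k\|^2=16\pi\im k .
$$
The map $V$ is a bijection from $\C_+$ onto $\Pi$. One therefore expects that only lumps remain in the region $z/t\in\Pi$ for large times. Our purpose is to find a substitute for \eqref{kato} and to use it to prove this form of the soliton resolution conjecture. We refer to \cite{KS} for background and numerical evidence.

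Let us recall what is known. Smooth local solutions of \eqref{KP} were constructed in \cite{IN}, and global solutions in \cite{MST} and \cite{Ke}. We shall work in the energy space
$$
\E=\{f\in L^2(\R^2):\ \p_xf,\ \p_x^{-1}\p_yf\in L^2(\R^2)\}\subset L^6(\R^2),
$$
where the energy $E(f)=\int (\p_xf)^2+3(\p_x^{-1}\p_yf)^2-2f^3$ is defined. The following result is due to Ionescu, Kenig and Tataru.

\begin{TA}[\cite{IKT}]
If $\p_x^ju_0\in\E$ for all $j\ge0$, the IVP \eqref{KP} has a unique solution with $\p_x^ju\in C(\R;\E)$ for all $j\ge0$. For every $T$ the data-solution map extends continuously to a map from $\E$ to $C([-T,T];\E)$. The quantities $\|u(t)\|$ and $E(u(t))$ are conserved, and so $\sup_t\|u(t)\|_\E<\infty$.
\end{TA}

The large time behavior of small localized solutions, which contain no lumps, was found in \cite{HN}, \cite{HIT} and \cite{DLP}. For large data, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} used virial identities to prove decay of the local mass in certain regions. Chen \cite{Ch} recently proved scattering for large localized solutions of KPII. The orbital stability of the set of ground states of KPI is due to de Bouard and Saut \cite{dBS}, and that of the lump to Liu and Wei \cite{LW}. Liu, Wei and Yang \cite{LWY} showed that the lump is the only ground state. We shall use \cite{dBS} and \cite{LWY} in the following combined form.

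\begin{TB}[\cite{dBS}, \cite{LWY}]
Let $\kappa>0$ and let $f_n\in\E$ satisfy $\|f_n\|^2\to16\pi\kappa$ and $E(f_n)\to E(Q_{i\kappa})=-64\pi\kappa^3$. Then, along a subsequence, suitable translates of $f_n$ converge to $Q_{i\kappa}$ in $\E$.
\end{TB}

To our knowledge, even the asymptotic stability of a single lump has remained open.

To state our results, let $G_k$ be the inverse of the Fourier multiplier
$$
\LL_k=i\p_y-\p_x^2-2ik\p_x .
$$
For real $f\in L^2$ define the regularized determinant
\begin{equation}\label{det}
\Delta_f(k)={\det}_3\big(I-\operatorname{sgn}(f)|f|^{1/2}G_k|f|^{1/2}\big),\qquad k\in\C_+ .
\end{equation}
We shall see that $\Delta_f$ is holomorphic and not identically zero. Its zeros play the role of the discrete spectrum in the inverse scattering theory of \cite{FA} and \cite{VA}.

Our first result holds for all solutions of finite energy.

\begin{theorem}\label{th.1}
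Let $u_0\in\E$ and let $u$ be the solution given by Theorem A. Let $(k_j)$ be the possibly empty family of zeros of $\Delta_{u_0}$ in $\C_+$, let $n_j$ be their multiplicities, and put $M_j=16\pi n_j\im k_j$. Then
\begin{equation}\label{LT}
\sum_jM_j\le\|u_0\|^2 .
\end{equation}
Moreover, for every bounded continuous function $\varphi$ which vanishes outside $\Pi$,
\begin{equation}\label{main}
\lim_{t\to\pm\infty}\int_{\R^2}\varphi(z/t)\,u^2(t,z)\,dz=\sum_jM_j\,\varphi(V(k_j)).
\end{equation}
\end{theorem}

For $\epsilon>0$ let $\Pi_\epsilon=\{x\ge y^2/12+\epsilon\}$. The point $V(k)$ lies in $\Pi_\epsilon$ exactly when $12(\im k)^2\ge\epsilon$. By \eqref{LT}, this happens for finitely many $k_j$.

\begin{theorem}\label{th.2}
{\rm(a)} Let $k_j$ be a simple zero of $\Delta_{u_0}$. There are points $z_j(t)$, with $z_j(t)/t\to V(k_j)$ as $t\to\pm\infty$, such that for all small $r>0$
\begin{equation}\label{one}
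\lim_{t\to\pm\infty}\|u(t)-Q_{k_j}(\cdot-z_j(t))\|_{L^2(|z-tV(k_j)|<r|t|)}=0 .
\end{equation}
If all the zeros with $V(k_j)\in\Pi_\epsilon$ are simple, then
\begin{equation}\label{res}
\lim_{t\to\pm\infty}\Big\|u(t)-\sum_{V(k_j)\in\Pi_\epsilon}Q_{k_j}(\cdot-z_j(t))\Big\|_{L^2(t\,\Pi_\epsilon)}=0 .
\end{equation}

{\rm(b)} For $u_0$ in a dense $G_\delta$ subset of $\E$ all the zeros of $\Delta_{u_0}$ are simple. For such data \eqref{res} holds for every $\epsilon>0$.
\end{theorem}

We call \emph{$N$-lump} a solution $U$, as in Theorem A, such that
$$
\Big\|U(t)-\sum_{j=1}^NQ_{k_j}(\cdot-a_j(t))\Big\|\to0\quad\text{and}\quad a_j(t)/t\to V(k_j)\qquad\text{as }t\to+\infty,
$$
with $k_1,\dots,k_N$ distinct. The lump and the rational solutions of \cite{MZ} are examples.

\begin{corollary}[Asymptotic stability]\label{cor.1}
Let $U$ be an $N$-lump and let $\epsilon>0$. There is $\delta>0$ with the following property. If $u_0\in\E$ and $\|u_0-U(0)\|<\delta$, then there are $k_j'$ with $|k_j'-k_j|<\epsilon$, and points $z_j(t)$ with $z_j(t)/t\to V(k_j')$, such that the function $h(t)=u(t)-\sum_{j=1}^NQ_{k'_j}(\cdot-z_j(t))$ satisfies
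$$
\lim_{t\to\pm\infty}\|h(t)\|_{L^2(t\,\Pi_\epsilon)}=0,\qquad \limsup_{t\to\pm\infty}\|h(t)\|\le\epsilon .
$$
\end{corollary}

\begin{remark}\hskip10pt

{\rm(a)} The limits above are taken over all times, not along a sequence. The same parameters $k_j$ occur at $t=-\infty$ and at $t=+\infty$.

{\rm(b)} Simplicity cannot be dropped in \eqref{res}, because KPI has rational traveling waves other than the lumps \cite{PS}. For a multiple zero we identify the mass and the velocity of the corresponding cluster, but not its profile.

{\rm(c)} We make no claim about scattering of the part of the solution which lies outside $t\,\Pi$.
\end{remark}

\begin{remark}
Several of our tools come from earlier work. The density $w^2$ below is the mass of the modified KP equation, taken at a complex spectral parameter. For KPII the corresponding Miura map was exploited in \cite{dBM} and \cite{KM}. Determinants and their local conservation laws are used in the spirit of \cite{KVZ} and \cite{KV}. We also use defect measures \cite{G}, \cite{T}, the concentration-compactness argument of \cite{Li}, and a blow-up argument familiar from the study of divergence-free measures (see \cite{DPR}). The new points are the kinetic identity \eqref{kin} and the monotonicity formula \eqref{mono}, which replaces \eqref{kato}.
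\end{remark}

Section 2 contains the conservation laws and the properties of $\Delta_f$. Theorem \ref{th.1} is proved in Section 3, and its consequences in Section 4.

\section{Preliminaries}

We use the unitary Fourier transform and the frequency coordinates
$$
p=\tfrac12(\eta/\xi-\xi),\qquad q=\tfrac12(\eta/\xi+\xi).
$$
The map $\zeta\mapsto-\zeta$ exchanges $p$ and $q$, and $\xi^2+3\eta^2/\xi^2=4(p^2+pq+q^2)$. For a function $b(p,q)$, the associated Fourier multiplier is denoted by $b(D)$. For $v\in\R^2$ put
$$
\lambda_k(v)=v_1+2kv_2+12k^2 .
$$
Every $v\notin\Pi$ has the form $(12pq,-6(p+q))$ with $p,q$ real, and this vector is the group velocity at the frequency $(p,q)$. Thus
\begin{equation}\label{lambda}
\lambda_k(v)=\begin{cases}12(k-p)(k-q),& v=(12pq,-6(p+q))\notin\Pi,\\ 12(k-k')(k-\overline{k'}),& v=V(k')\in\Pi.\end{cases}
\end{equation}
We always write $\kappa=\im k$. The operator $\LL_k$ has symbol $d_k=\xi^2+2k\xi-\eta=2\xi(k-p)$. Hence $R_k=\p_xG_k$ has symbol
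$$
r_k=\frac{i}{2(k-p)} .
$$
Let $X$ be the space with norm $\|f\|_X=\|f\|+\|\p_xf\|$.

\begin{lemma}\label{bil}
Let $\kappa\ge1$. Then $R_k$ maps $X$ boundedly into $L^2\cap L^6$, and
\begin{equation}\label{bilinear}
\|R_kf\cdot R_kg\|\le C\kappa^{-1}\|f\|_X\|g\|,\qquad \|R_kf\cdot R_kg\|_X\le C\kappa^{-1}\|f\|_X\|g\|_X .
\end{equation}
\end{lemma}

\begin{proof}
Since $d\zeta=2|\xi|\,d\xi\,dp$, we have $\langle\xi\rangle^{-1}r_k\in L^3$. The $L^6$ bound then follows from the Hausdorff--Young inequality. The second estimate in \eqref{bilinear} follows from the first by the Leibniz rule.

By Cauchy--Schwarz, the first estimate reduces to
$$
\sup_\zeta\int\langle\xi_1\rangle^{-2}|r_k(\zeta_1)|^2|r_k(\zeta-\zeta_1)|^2\,d\zeta_1\le C\kappa^{-2}.
$$
As a function of $\eta$, $|r_k|^2$ is $\pi|\xi|/(2\kappa)$ times a Poisson kernel of width $2\kappa|\xi|$. Put $\xi_2=\xi-\xi_1$, $s=\xi_1-\xi/2$ and $\ell=|\xi_1|+|\xi_2|=\max(|\xi|,2|s|)$. By the semigroup property of the Poisson kernel, the integral equals
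$$
\frac{\pi}{2\kappa}\int\frac{|\xi_1\xi_2|\,\ell}{\langle\xi_1\rangle^2\big((c+2s^2)^2+4\kappa^2\ell^2\big)}\,ds
$$
for some real $c=c(\zeta,k)$.

If $|s|\le|\xi|/4$, then $|\xi_1|\ge|\xi|/4$, and this region contributes $O(\kappa^{-3})$. In the remaining region $2|s|\le\ell\le4|s|$, so its contribution is at most
$$
\frac C\kappa\int\frac{ds}{(2s+c/s)^2+\kappa^2}\le \frac C{\kappa^{2}}.
$$
For the last inequality, note that $|2s+c/s|\ge2|s|$ if $c\ge0$, while $(2s+c/s)'\ge2$ on each half-line if $c<0$.
\end{proof}

We turn to the determinant. The set $\{|d_k|<s\}$ has measure $\pi s^2/(2\kappa)$. We apply Cwikel's inequality
$$
\|a(z)b(D)\|_{\mathfrak I_{4,\infty}}\le C\|a\|_{L^4}\|b\|_{L^{4,\infty}(d\zeta)}
$$
(see \cite{Cw}, \cite{Si}) with $a=|f|^{1/2}$ and $b=|d_k|^{-1/2}$. It shows that the operator $K$ in \eqref{det} satisfies $\|K\|_{\mathfrak I_3}\le C\kappa^{-1/2}\|f\|$ and depends continuously on $f\in L^2$. It is weakly holomorphic in $k$, hence holomorphic.

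By the standard properties of $\det_3$ \cite[Ch.~9]{Si}, $\Delta_f$ is holomorphic in $\C_+$ and depends continuously on $f\in L^2$, locally uniformly in $k$. Furthermore
\begin{equation}\label{detbound}
|\Delta_f(k)|\le\exp\big(C\kappa^{-3/2}\|f\|^3\big),\qquad |\Delta_f(k)-1|\le\tfrac12\quad\text{if }\kappa\ge C\|f\|^2 .
\end{equation}

We shall use two symmetries of the equation. The first is $u\mapsto u(-t,-z)$. It replaces $G_k$ by its transpose and leaves the determinant unchanged. The second is the Galilean change of variables
$$
(x,y)\mapsto(x+2ay+12a^2t,\ y+12at),\qquad a\in\R .
$$
It preserves $\E$, and it shifts the zeros of the determinant and the parameters of the lumps by $-a$.

For real $u\in L^2$ we define a meromorphic function on $\C_+$ by
\begin{equation}\label{H}
H_u(k)=\int\frac{|\widehat u(\zeta)|^2\,d\zeta}{12(k-p)(k-q)}+\frac{2\pi}{3i}\,\frac{\Delta_u'(k)}{\Delta_u(k)} .
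\end{equation}
For large $\kappa$ it is the integral of a simple density.

\begin{lemma}\label{ric}
For every $B>0$ there is $\kappa_0\ge1$ such that the following holds when $\kappa\ge\kappa_0$ and $\|u\|_X\le B$. The equation
\begin{equation}\label{riccati}
f=u+w^2,\qquad w=R_kf,
\end{equation}
has a unique solution with $\|f\|_X\le2B$, and $f$ depends analytically on $u\in X$. Moreover,
\begin{equation}\label{small}
\|R_kh\cdot R_kg\|\le\tfrac14\|g\|\qquad\text{whenever }\|h\|_X\le10B,
\end{equation}
and, for real $u$,
\begin{equation}\label{trace}
H_u(k)=-\frac13\int w^2\,dz .
\end{equation}
\end{lemma}

\begin{proof}
Everything except \eqref{trace} follows from \eqref{bilinear} and the contraction principle. By \eqref{detbound}, if $\kappa_0$ is large, both sides of \eqref{trace} are continuous in $u\in X$ and analytic along rays. So we may assume that $u$ is a small multiple of a fixed function in $C_c^\infty$.

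Integration in $\eta$ gives the convolution kernel
$$
G_k(z)=-\frac{i\operatorname{sgn}y}{2\pi}\int_{y\xi>0}e^{ix\xi+iy(\xi^2+2k\xi)}\,d\xi .
$$
By van der Corput's lemma $|G_k(z)|\le C|y|^{-1/2}$. An integration by parts yields
\begin{equation}\label{dG}
\p_kG_k(z)=\frac{i}{2\pi}-i(x+2ky)\,G_k(z).
\end{equation}
We have $\log\Delta_u=-\sum_{n\ge3}n^{-1}\operatorname{tr}K^n$, where
$$
\operatorname{tr}K^n=\int\prod_{l=1}^nu(z_l)\,G_k(z_l-z_{l+1})\,dz_1\cdots dz_n,\qquad z_{n+1}=z_1 .
$$
This formula is clear for a mollified kernel. It passes to the limit because the integral converges absolutely for $n\ge3$.

Differentiate it using \eqref{dG}. The terms containing $x+2ky$ cancel around the cycle. Therefore
\begin{equation}\label{dlog}
\frac{\Delta_u'}{\Delta_u}=-\frac i{2\pi}\Big(\int u\psi-\int u-\int u\,G_ku\Big),\qquad \psi=\sum_{n\ge0}(G_ku)^n1 .
\end{equation}
The function $\psi-1$ and its derivatives up to order two are uniformly small. Also $\psi-1=G_k(u\psi)\in L^3$ and $\p_x\psi=R_k(u\psi)\in X$.

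The function $h=\log\psi$ solves $\LL_kh=u+(\p_xh)^2$. By uniqueness in \eqref{riccati} we get $\p_xh=w$. It follows that
$$
u\psi-u-w^2=\LL_k(\psi-1-h),\qquad \psi-1-h\in L^{3/2}.
$$
Testing against $\chi(z/L)$, with $\chi$ a cutoff and $L\to\infty$, gives $\int u\psi-\int u=\int w^2$. Finally, symmetrization in $\zeta\mapsto-\zeta$ shows that
$$
\int u\,G_ku=-\int\frac{|\widehat u|^2\,d\zeta}{4(k-p)(k-q)}.
$$
Now \eqref{trace} follows from \eqref{dlog}.
\end{proof}

From now on $u$ is the solution in Theorem \ref{th.1} and $B=2\sup_t\|u(t)\|_X$. For $\kappa\ge\kappa_0$, let $f$ and $w$ solve \eqref{riccati} at each time. We define
\begin{equation}\label{dens}
\begin{gathered}
J=\big(3(\p_x^{-1}\p_yu)^2-3(\p_xu)^2+4u^3,\ -6u\,\p_x^{-1}\p_yu\big),\\
\rho_k=-\tfrac13w^2,\qquad \sigma_k=4kw^2-2iuw-\tfrac{4i}3w^3,\qquad \tau_k=u^2-2k\sigma_k-12k^2\rho_k .
\end{gathered}
\end{equation}
These functions are bounded in $L^1(\R^2)$, uniformly in $t$.

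\begin{lemma}\label{laws}
In the sense of distributions,
\begin{equation}\label{cons}
\p_tu^2+\operatorname{div}J=-\p_x^3u^2,\qquad \p_t\rho_k+\p_x\tau_k+\p_y\sigma_k=\mathcal R_k,
\end{equation}
where $\mathcal R_k$ is a linear combination of spatial derivatives of order two and three of $w^2$, $uw$ and $w^3$.
\end{lemma}

\begin{proof}
By Theorem A and continuity we may assume that $\p_x^ju\in C(\R;\E)$ for all $j$. Replace $u$ by its Fourier truncation to $|p|,|q|\le L$. The new function, still called $u$, belongs to $C^1(\R;H^\infty)$. It solves the equation in \eqref{KP} with a right-hand side $g$ which tends to zero in $L^2$ as $L\to\infty$, locally uniformly in $t$. Multiplying by $2u$ and letting $L\to\infty$ gives the first identity.

The map $u\mapsto f$ is analytic and commutes with translations, so $w\in C^1(\R;H^\infty)$. Put
$$
\p_*=i(\p_y-2k\p_x),\qquad \p_\circ=\p_t-12k\p_y+12k^2\p_x .
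$$
The equations for $w$ and $u$ become
$$
\p_*w=\p_x(w_x+w^2+u),\qquad \p_x(\p_\circ u+u_{xxx}+6uu_x)+3\p_*^2u=\p_xg .
$$
Define
$$
e=\p_\circ w+\p_x(4w_{xx}+12ww_x+4w^3+6uw+3u_x)+3\p_*u,\qquad \gamma=6uw+4w^3 .
$$
Substituting the equation for $\p_*w$ and expanding, one finds the two identities
\begin{gather}
\p_*e-\p_x(e_x+2we)=\p_xg,\label{ida}\\
\p_\circ w^2=3\p_xu^2-\p_*\gamma+\p_x^2\gamma+2\p_x^3w^2-6\p_x\p_*w^2+2we.\label{idb}
\end{gather}
Identity \eqref{ida} says that $e=R_k(2we+g)$. By \eqref{small}, $\|2we+g\|\le2\|g\|$, and so $we\to0$ in $L^2$ as $L\to\infty$. In the limit, \eqref{idb} multiplied by $-1/3$ is the second identity in \eqref{cons}.
\end{proof}

The last tool lets us commute multipliers with slowly varying cutoffs. Call a symbol $b(\zeta)$ \emph{admissible} if it is bounded and $|\nabla_\zeta b|\le C(1+|\zeta|^{-1})$. Functions of $(p,q)$ in $C_c^\infty(\R^2)$ are admissible. So are $r_k(\pm\zeta)$, because $|\nabla r_k|\le C\langle\xi\rangle/|d_k|$ and $|d_k|\ge c\,(|\xi|+\min(|\zeta|,1))$.

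\begin{lemma}\label{comm}
Let $T_n\to\infty$, $\chi\in C_c^\infty(\R^2)$ and $\chi_n=\chi(\cdot/T_n)$. Let $b$ be admissible, and suppose that $T_ng_n(T_n\cdot)\rightharpoonup0$ in $L^2$. Then $\|[b(D),\chi_n]g_n\|\to0$.
\end{lemma}

\begin{proof}
After rescaling, the cutoff is $\chi$, the symbols are $b_n=b(\cdot/T_n)$, and $g_n\rightharpoonup0$. By uniform approximation we may assume instead that $\widehat\chi\in C_c^\infty$.

Let $P$ be the projection on $|\zeta|\le L$. For large $L$, Schur's test gives
$$
\|[b_n(D),\chi](I-P)\|\le C(T_n^{-1}+L^{-1}).
$$
Every subsequence of $(b_n)$ has a further subsequence which converges pointwise away from the origin. Hence $b_n(D)g_n\rightharpoonup0$. Since $\chi P$ is compact,
$$
[b_n(D),\chi]Pg_n=b_n(D)\chi Pg_n-\chi P\,b_n(D)g_n\to0 .
$$
Letting $L\to\infty$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{th.1}}

Here is the plan. We view the solution at the scale $|z|\sim t\sim T_n\to\infty$, where $u^2$ becomes a measure. Away from the atoms of this measure the nonlinear terms in \eqref{dens} disappear, and we see linear waves. On the atoms all the conserved densities have to move with the same velocity. Both cases are described by one kinetic identity, which depends on $k$. Its poles in $k$ give the lumps, and its jump across the real axis gives a monotonicity formula for everything else.

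By the symmetry $u(-t,-z)$ it suffices to consider $t\to+\infty$. Fix $T_n\to+\infty$. It is enough to prove \eqref{main} along a subsequence of $(T_n)$, and we pass to subsequences without further notice. Until Step 5, $k$ belongs to the countable set
$$
\mathbb K=\{i\kappa:\ \kappa\in\mathbb Q,\ \kappa\ge\kappa_0\}.
$$

\step{Step 1. The limit measures}

Suppose that $F(t,z)$ is bounded in $L^\infty_tL^1_z$. Then $T_n^2F(T_nt,T_nz)$ converges weakly to a measure $F^\infty=F_t^\infty\,dt$ on $(0,\infty)\times\R^2$, and the total variation of $F_t^\infty$ is bounded in $t$. Put $m=(u^2)^\infty$. The right-hand sides in \eqref{cons} vanish in the limit, so
\begin{equation}\label{limit}
\begin{gathered}
\p_tm+\operatorname{div}J^\infty=0,\qquad \p_t\rho_k^\infty+\p_x\tau_k^\infty+\p_y\sigma_k^\infty=0,\\
\tau_k^\infty+2k\sigma_k^\infty+12k^2\rho_k^\infty=m .
\end{gathered}
\end{equation}

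By \eqref{cons}, the rescaled $u^2$ and $\rho_k$ are equicontinuous in $t$ as distributions. Hence they converge for \emph{every} $t\ge0$, locally uniformly in $t$, to weakly continuous families $m_t$ and $\rho^\infty_{k,t}$. At $t=0$ we have $m_0=\|u_0\|^2\delta_0$ and, by \eqref{trace}, $\rho^\infty_{k,0}=H_{u_0}(k)\delta_0$. Testing \eqref{limit} against $\chi(z/L)$ and letting $L\to\infty$ gives
\begin{equation}\label{total}
m_t(\R^2)=\|u_0\|^2,\qquad \rho_{k,t}^\infty(\R^2)=H_{u_0}(k).
\end{equation}
In particular no mass is lost at infinity. The convergence to $m_t$ therefore holds against all bounded continuous functions.

By Cauchy--Schwarz, the second component of $J^\infty$ satisfies
\begin{equation}\label{J2}
\Big|\int\varphi\,dJ_2^\infty\Big|\le C\int\|\varphi(t)\|_{L^2(m_t)}\,dt .
\end{equation}
We test the first equation in \eqref{limit} against bounded approximations of $|z|$, and against $L^2y^2/(L^2+y^2)$. Using \eqref{J2} in the second case, we obtain
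\begin{equation}\label{zmom}
\int|z|\,dm_t\le Ct,\qquad \int y^2\,dm_t\le Ct^2 .
\end{equation}

\step{Step 2. Localization}

The functions $U_n(t,z)=T_nu(T_nt,T_nz)$ are bounded in $L^2$ and satisfy
$$
\p_tU_n-3\p_x^{-1}\p_y^2U_n=-T_n^{-2}\p_x^3U_n-3T_n^{-1}\p_xU_n^2,\qquad U_n(0)\rightharpoonup0 .
$$
Pair this equation with solutions of $\p_t\phi=3\p_x^{-1}\p_y^2\phi$ whose Fourier transforms lie in $C_c^\infty(\{\xi\neq0\})$. This shows that $U_n(t)\rightharpoonup0$ for every $t$. The function $w^2$ is bounded in $L^1\cap L^2$, so its rescalings also tend weakly to zero. Thus Lemma \ref{comm} applies to $u$, $w^2$ and $f$ at the times $T_nt$.

Fix $t$ and $\chi\in C_c^\infty$, and evaluate all functions at time $T_nt$. By Lemma \ref{comm} and the $L^6$ bound in Lemma \ref{bil},
\begin{equation}\label{loc1}
\chi_nw=R_k(\chi_nf)+o(1)\ \text{ in }L^2\cap L^4,\qquad \|\chi_nR_k(w^2)\|\le C\|\chi_nw^2\|+o(1).
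\end{equation}
Consequently $\chi_nf=\chi_nu+R_kf\cdot R_k(\chi_nf)+o(1)$ in $L^2$, and \eqref{small} gives
\begin{equation}\label{loc2}
\|\chi_nf\|\le2\|\chi_nu\|+o(1).
\end{equation}
Combining \eqref{loc1}, \eqref{bilinear} and \eqref{loc2}, we get
\begin{equation}\label{loc3}
\|\chi_n^2w^2\|\le C\|\chi_nu\|\,\big(\|\chi_nf\|+\|\chi_n\p_xf\|\big)+o(1).
\end{equation}
The error terms are bounded uniformly in $t$. By dominated convergence they remain $o(1)$ after integration over bounded time intervals.

\step{Step 3. Away from the atoms}

Let $\A=\{(t,z):t>0,\ m_t(\{z\})>0\}$. This is an $F_\sigma$ set. Put $\omega=(|w|^4)^\infty$ and $\omega'=(|f|^2+|\p_xf|^2)^\infty$. For real test functions $\varphi(t,z)$, estimate \eqref{loc3} gives
$$
\int\varphi^4\,d\omega\le C\,\sup_t\int\varphi^2\,dm_t\,\cdot\int\varphi^2\,d\omega' .
$$
Let $\Gamma$ be a compact set disjoint from $\A$, and let $\epsilon>0$. By weak continuity of $m_t$, each point of $\Gamma$ has a neighborhood $I\times O$ such that $m_t(O)<\epsilon$ for $t\in I$. Cover $\Gamma$ with a fine grid of cutoffs having bounded overlap, and add the resulting inequalities. We get $\omega(\Gamma)\le C\epsilon$, with $C$ independent of $\epsilon$. Hence $\omega$ is carried by $\A$.

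Next we introduce a defect measure. For $b\in C_c^\infty(\R^2)$ consider
$$
\Lambda(\varphi,b)=\int\varphi\,d(u\,b(D)u)^\infty .
$$
By Lemma \ref{comm}, $\Lambda(\varphi^2,b^2)\ge0$ for real $\varphi$ and $b$. As in \cite{G} and \cite{T}, the positive bilinear form $\Lambda$ is given by a positive measure $\mu^0$ in the variables $(t,z,p,q)$. By Lemma \ref{comm} again,
\begin{equation}\label{defect}
\int\varphi\,d\big(b_1(D)u\ \overline{b_2(D)u}\,\big)^\infty=\int\varphi\,b_1\overline{b_2}\,d\mu^0 .
\end{equation}
Since $u$ is bounded in $\E$, its part with $|p|+|q|\ge L$ has $L^2$ norm $O(1/L)$. Therefore \eqref{defect} holds for all bounded smooth $b_1,b_2$, and $\mu^0$ projects onto $m$. The energy bound also gives $\int(p^2+q^2)\,d\mu^0_t\le C$. Since $u$ is real, $\mu^0$ is symmetric in $p$ and $q$.

Now write $w=R_ku+R_k(w^2)$. The quadratic parts of $\rho_k$ and $\sigma_k$ are
$$
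-\tfrac13(R_ku)^2\qquad\text{and}\qquad 4k(R_ku)^2-2iuR_ku .
$$
With $v=(12pq,-6(p+q))$, their symmetrized symbols are $1/\lambda_k(v)$ and $v_2/\lambda_k(v)$.

Each of the remaining terms is the product of $w^2$ or $R_k(w^2)$ with a function bounded in $L^2$. By \eqref{loc1}, on a bounded time interval the limit of such a term, tested against $\varphi$, is at most $C\|\varphi\|_{L^2(\omega)}$. These limits are thus absolutely continuous with respect to $\omega$, and they vanish outside $\A$. Using the last relation in \eqref{limit} to compute $\tau_k^\infty$, we conclude that
\begin{equation}\label{diffuse}
(\rho_k^\infty,\tau_k^\infty,\sigma_k^\infty)=\int_{p,q}\frac{(1,v)}{\lambda_k(v)}\,d\mu^0\qquad\text{outside }\A .
\end{equation}

\step{Step 4. The atoms}

We first show that there is a velocity field $W$ on $\A$ such that
\begin{equation}\label{atoms}
J^\infty=Wm,\qquad (\rho_k^\infty,\tau_k^\infty,\sigma_k^\infty)=\frac{(1,W)}{\lambda_k(W)}\,m\qquad\text{on }\A .
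\end{equation}
Write $(m,J^\infty)=\mathbf a\,\nu$ and $(\rho_k^\infty,\tau_k^\infty,\sigma_k^\infty)=\mathbf b\,\nu$, where $\nu$ is the sum of the total variations of these measures. Then $\nu(I\times\R^2)\le C|I|$ for every interval $I$.

Let $P=(t_0,z_0)\in\A$ be a Lebesgue point of $\mathbf a$ and $\mathbf b$ with respect to $\nu$. Let $\nu_*$ be a weak limit of the measures $r^{-1}\nu(P+r\,\cdot)$ as $r\to0$. It also satisfies $\nu_*(I\times\R^2)\le C|I|$, and \eqref{limit} gives
$$
\mathbf a(P)\cdot\nabla_{t,z}\,\nu_*=\mathbf b(P)\cdot\nabla_{t,z}\,\nu_*=0 .
$$
By \eqref{limit}, there is $c>0$ such that the disc $|z-z_0|<r$ has $m_t$-measure at least $m_{t_0}(\{z_0\})/2$ whenever $|t-t_0|\le cr$. Hence $\nu_*\ne0$, and the time component $a_0(P)$ is positive.

The vector $\mathbf b(P)-\mathbf a(P)\,b_0(P)/a_0(P)$ has no time component, and $\nu_*$ is invariant under translations along its real and imaginary parts. Since $\nu_*$ is nonzero and finite on time slabs, this vector is zero. So $\mathbf b(P)$ is a multiple of $\mathbf a(P)$. Together with the last relation in \eqref{limit}, this proves \eqref{atoms} with $W=dJ^\infty/dm$.

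We next show that atoms with velocity in $\Pi$ have quantized mass. By \eqref{atoms}, for almost every $t$ each atom $z_0$ of $m_t$ satisfies
$$
\rho^\infty_{k,t}(\{z_0\})=\frac{M}{\lambda_k(W)}\quad\text{for all }k\in\mathbb K,\qquad M=m_t(\{z_0\}),\quad W=W(t,z_0).
$$
Fix such $t$ and $z_0$. We claim that
\begin{equation}\label{quant}
\text{if }W=V(k')\in\Pi,\quad\text{then }\ M=16\pi n\im k'\ \text{ for some integer }n\ge1 .
\end{equation}

Let $0\le\chi\le1$ be equal to $1$ near $z_0$ and supported in $|z-z_0|<r$. At time $T_nt$, let $\tilde f$ be the solution of \eqref{riccati} with $\chi_nu$ in place of $u$. By \eqref{loc1},
$$
\chi_nf-\tilde f=R_k(\chi_nf+\tilde f)\cdot R_k(\chi_nf-\tilde f)+\chi_n(1-\chi_n)w^2+o(1)\qquad\text{in }L^2 .
$$
From \eqref{small}, \eqref{loc2} and $w^2=f-u$ we obtain
$$
\limsup_n\|\chi_nf-\tilde f\|^2\le C\,m_t(\{0<|z-z_0|<r\}),
$$
and the right side tends to zero with $r$. We now use \eqref{trace} and \eqref{loc1}, and let $r=r_n$ tend to zero slowly. This produces real functions $g_n$, bounded in $L^2$, such that $H_{g_n}(k)\to M/\lambda_k(W)$ for all $k\in\mathbb K$.

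By \eqref{detbound} and Montel's theorem, $\Delta_{g_n}$ converges in $\C_+$ to a holomorphic function $\Delta_*$ which has no zeros with $\kappa\ge\kappa_0$. The first term in \eqref{H} also converges to a holomorphic function. By the identity theorem,
$$
\frac{M}{\lambda_k(W)}-\frac{2\pi}{3i}\,\frac{\Delta_*'(k)}{\Delta_*(k)}\quad\text{is holomorphic in }\C_+ .
$$
Comparing residues at $k'$, we find that $M/(24i\im k')=2\pi n/(3i)$, where $n$ is the order of vanishing of $\Delta_*$ at $k'$. This proves \eqref{quant}.

\step{Step 5. The kinetic identity and its poles}

We define a positive measure $\mu=\mu_t\,dt$ in the variables $(t,z,v)$. Outside $\A$ it is the image of $\mu^0$ under $(p,q)\mapsto v$. On $\A$ it is $m\otimes\delta_{v=W}$. The measure $\mu$ projects onto $m$. By Step 3, \eqref{atoms} and \eqref{J2},
\begin{equation}\label{vmom}
\int(|v_1|+v_2^2)\,d\mu_t\le C\qquad\text{for almost every }t .
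\end{equation}
Let $k\in\mathbb K$ and $\varphi\in C_c^\infty((0,\infty)\times\R^2)$. Equations \eqref{limit}, \eqref{total}, \eqref{diffuse} and \eqref{atoms} give
\begin{equation}\label{kin}
\int\frac{\p_t\varphi+v\cdot\nabla_z\varphi}{\lambda_k(v)}\,d\mu=0,\qquad\quad \int\frac{d\mu_t}{\lambda_k(v)}=H_{u_0}(k)\quad\text{for a.e. }t .
\end{equation}

Let $\mu^{\rm r}$ be the part of $\mu$ where $v\notin\Pi$. By \eqref{lambda} and \eqref{vmom}, its contributions to \eqref{kin} are holomorphic in $\C_+$.

By \eqref{quant}, the rest of $\mu_t$ is a sum of point masses $16\pi n\im k'$ with velocities $V(k')$. The total mass is finite, so only finitely many $k'$ lie above any given height. The second integral in \eqref{kin} is therefore meromorphic in $\C_+$, and each point mass contributes the residue $2\pi n/(3i)$ at $k'$. By the identity theorem this integral equals $H_{u_0}$ throughout $\C_+$. Comparing poles with \eqref{H}, we obtain
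$$
\mu=\mu^{\rm r}+\sum_j\mu^j\otimes\delta_{v=V(k_j)},\qquad \mu_t^j(\R^2)=M_j\quad\text{for a.e. }t .
$$
This proves \eqref{LT}.

The first integral in \eqref{kin} is now also meromorphic in $\C_+$, so it vanishes identically. Its residue at $k_j$ gives $(\p_t+V(k_j)\cdot\nabla_z)\mu^j=0$. Since $\mu_t^j\le m_t$, and $m_t$ concentrates at the origin as $t\to0$, it follows that
\begin{equation}\label{rays}
\mu_t^j=M_j\,\delta_{tV(k_j)} .
\end{equation}
Hence the first identity in \eqref{kin} holds for $\mu^{\rm r}$ alone, for all $k\in\C_+$. By conjugation it holds for all $k\notin\R$.

\step{Step 6. The monotonicity formula}

For $v\notin\Pi$, let $p,q$ be the real roots of $\lambda_k(v)$. For a function $\theta$ of one variable, let $\theta[p,q]$ be its divided difference, that is, the mean of $\theta'$ between $p$ and $q$. The divided difference of $s\mapsto(k-s)^{-1}$ is $12/\lambda_k(v)$.

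If $\theta\in C_c^\infty(\R)$, its Poisson integrals are superpositions of the functions $(k-s)^{-1}$ with $k\notin\R$, and their derivatives converge uniformly to $\theta'$. By \eqref{vmom}, we may thus replace $1/\lambda_k(v)$ by $\theta[p,q]$ in the identity for $\mu^{\rm r}$. Taking limits of sums of products $\theta(s)\varphi(t,z)$, we get
\begin{equation}\label{jump}
\int(\p_t+v\cdot\nabla_z)\,F[p,q]\,d\mu^{\rm r}=0
\end{equation}
for all $F(s,t,z)\in C_c^\infty(\R\times(0,\infty)\times\R^2)$. Here the divided difference is taken in $s$.

Put
$$
Z_s=x+2sy+12s^2t,\qquad Y_s=y+12st .
$$
Along the vector field $\p_t+v\cdot\nabla_z$, the functions $Z_p$ and $Z_q$ are constant. The derivatives of $Y_p$ and $Y_q$ along it are $6(p-q)$ and $6(q-p)$.

Let $\phi$ be smooth and nondecreasing, with $\phi$ and $\phi'$ bounded, $\phi=0$ on $(-\infty,0]$ and $\phi>0$ on $(0,\infty)$. We choose
$$
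F=Y_s\,\phi(Z_s),\qquad \Phi=6\big(\phi(Z_p)+\phi(Z_q)\big).
$$
Since $Z_q-Z_p=2(q-p)(y-tv_2)$, a direct computation gives
\begin{equation}\label{symbol}
(\p_t+v\cdot\nabla_z)F[p,q]=\Phi,\qquad F[p,q]=t\,\Phi+2(y-tv_2)^2\,\phi[Z_p,Z_q].
\end{equation}
Both terms in the second formula are nonnegative. They are integrable by \eqref{zmom} and \eqref{vmom}.

The function $F$ does not have compact support, so we apply \eqref{jump} to
$$
\beta(t)\,\chi(z/L')\,F_L,\qquad F_L=\theta(s/L)F .
$$
Here $\beta\in C_c^\infty(0,\infty)$, and $\chi,\theta$ are cutoffs with values in $[0,1]$, equal to $1$ near the origin. We remove $\chi$ and $\theta$ in turn.

If $F_L[p,q]\ne0$, then one of $p,q$ is $O(L)$, and so $|v|\le C_L(1+|p-q|)$. Hence $(1+|v|)\,|F_L[p,q]|\le C_L\langle y\rangle^2$ on the support of $\beta$. By \eqref{zmom} we may let $L'\to\infty$.

Next, $\p_sF=12t\phi(Z_s)+2Y_s^2\phi'(Z_s)\ge0$. Therefore $|F_L[p,q]|\le F[p,q]+C(|y|+t)$ for $L\ge1$. Moreover, the derivative of $F_L[p,q]$ along the vector field is $6\theta(p/L)\phi(Z_p)+6\theta(q/L)\phi(Z_q)$. So we may let $L\to\infty$ by dominated convergence.

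We conclude that $\mathcal I(t)=\int F[p,q]\,d\mu_t^{\rm r}$ satisfies $\mathcal I'=\int\Phi\,d\mu_t^{\rm r}$. By \eqref{symbol},
\begin{equation}\label{mono}
\frac{d}{dt}\,\frac{\mathcal I(t)}t=-\frac2{t^2}\int(y-tv_2)^2\,\phi[Z_p,Z_q]\,d\mu_t^{\rm r}\le0 .
\end{equation}

On the other hand, $\phi(Z_p)\le C(|x|+|p||y|+p^2t)$, similarly for $q$, and $p^2+q^2\le C(|v_1|+v_2^2)$. Thus \eqref{symbol}, \eqref{zmom} and \eqref{vmom} give $0\le\mathcal I(t)\le Ct^2$. The function $\mathcal I(t)/t$ is nonnegative and nonincreasing, and it tends to zero as $t\to0$. Hence $\mathcal I=0$.

It follows that $Z_p\le0$ almost everywhere with respect to $\mu^{\rm r}$. Since $\min_sZ_s=x-y^2/(12t)$, the measure $\mu^{\rm r}$ gives no mass to the region $z/t\in\Pi$.

\step{Step 7. Conclusion}

Let $\varphi\in C_c(\Pi)$ and $k\in\mathbb K$. By \eqref{rays} and Step 6, for almost every $t$,
\begin{equation}\label{final}
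\int\varphi(z/t)\,dm_t=\sum_jM_j\,\varphi(V(k_j)),\qquad \int\varphi(z/t)\,d\rho^\infty_{k,t}=\sum_j\frac{M_j\,\varphi(V(k_j))}{\lambda_k(V(k_j))}.
\end{equation}
The left sides are continuous in $t$, so \eqref{final} also holds at $t=1$. Thus the restriction of $m_1$ to $\Pi$ is $\sum_jM_j\delta_{V(k_j)}$. By Step 1 this gives \eqref{main} along $(T_n)$, and Theorem \ref{th.1} is proved.

\section{Proofs of Theorem \ref{th.2} and Corollary \ref{cor.1}}

\step{Proof of Theorem \ref{th.2} (a)}

By the two symmetries we may assume that $t\to+\infty$ and that $k_j=i\kappa_j$. Put $M=16\pi\kappa_j$. The points $V(k_l)$ do not accumulate in $\Pi$. Choose $\chi\in C_c^\infty(\Pi)$, with $0\le\chi\le1$, equal to $1$ near $V(k_j)$ and to $0$ near the other points $V(k_l)$.

Let $T_n\to\infty$, evaluate all functions at time $T_n$, and put $g_n=\chi_nu$. We shall show that, along a subsequence, translates of $g_n$ converge to $Q_{k_j}$ in $L^2$. The idea is to read off the energy of $g_n$ from \eqref{final} as $k\to\infty$.

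By Theorem \ref{th.1}, $\|g_n\|^2\to M$ and $\|(\chi_n^2-\chi_n^3)u\|\to0$. Since $u$ is bounded in $L^2\cap L^6$, we may assume that $\int g_n^3$ and $\int\chi_n^2u^3$ converge to the same number $c$.

Let $\nu_n$ be the image of $|\widehat{g_n}|^2d\zeta$ under $\zeta\mapsto(p,q)$. For admissible $b$, Lemma \ref{comm} gives $\|b(D)g_n\|\le\|b(D)u\|+o(1)$. By the energy bound, $(\nu_n)$ is therefore tight. It converges to a measure $\nu$ of mass $M$ with $\int(p^2+q^2)\,d\nu<\infty$.

Let $k=i\kappa\in\mathbb K$ and $S=2\kappa R_k$. The symbol of $S$ is $(1+ip/\kappa)^{-1}$. Both $S$ and its transpose $S^t$ are contractions on $L^2$ and on $\E$, and
$$
\|Su-u\|+\|S^tu-u\|\le C/\kappa .
$$
Interpolation with $L^6$ gives $\|Su-u\|_{L^4}\le C\kappa^{-1/4}$. Also
$$
w^2-(R_ku)^2=R_k(f+u)\cdot R_k(w^2),
$$
and by \eqref{bilinear} the norm of this function is at most $C\kappa^{-1}\|w^2\|$. Consequently $4\kappa^2w^2=u^2+O(\kappa^{-1/4})$ in $L^2$, uniformly in time. Inserting this in $w=R_ku+R_k(w^2)$, we find
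$$
4\kappa^2\int\chi_n^2w^2=\int\chi_n^2(Su)^2+\frac1{2\kappa^2}\int S^t(\chi_n^2u)\,u^2+O(\kappa^{-9/4}).
$$

Let $n\to\infty$. We use \eqref{final} at $t=1$ on the left and Lemma \ref{comm} on the right, and obtain
$$
\frac{M}{1-\kappa_j^2/\kappa^2}=\int\frac{d\nu}{(1+ip/\kappa)(1+iq/\kappa)}+\frac{c}{2\kappa^2}+O(\kappa^{-9/4}).
$$
Take real parts, subtract $M$, multiply by $\kappa^2$, and let $\kappa\to\infty$. Dominated convergence yields
\begin{equation}\label{energy}
4\int(p^2+pq+q^2)\,d\nu-2c=-4\kappa_j^2M=-64\pi\kappa_j^3 .
\end{equation}

Let $b\in C_c^\infty(\R^2)$ be real, symmetric in $(p,q)$ and equal to $1$ near the origin. Let $\tilde g_n$ be the result of applying the multiplier $b(p/L_n,q/L_n)$ to $g_n$, where $L_n\to\infty$ slowly enough. Then $\tilde g_n\in\E$ is real and $\|\tilde g_n-g_n\|\to0$. The quadratic part of $E(\tilde g_n)$ converges to the first term in \eqref{energy}. In particular $\tilde g_n$ is bounded in $L^6$, and so $\int\tilde g_n^3\to c$.

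Thus $\|\tilde g_n\|^2\to16\pi\kappa_j$ and $E(\tilde g_n)\to-64\pi\kappa_j^3$. By Theorem B, translates of $g_n$ converge to $Q_{k_j}$ in $L^2$ along a subsequence.

Since $(T_n)$ was arbitrary, there are points $z_j(t)$ such that
$$
\|\chi(\cdot/t)u(t)-Q_{k_j}(\cdot-z_j(t))\|\to0 .
$$
Theorem \ref{th.1} forces $z_j(t)/t\to V(k_j)$, and \eqref{one} follows. By Theorem \ref{th.1} again, the mass of $u(t)$ in the part of $t\,\Pi_\epsilon$ outside the discs in \eqref{one} tends to zero. This gives \eqref{res}.

\step{Proof of Theorem \ref{th.2} (b)}

Let $\mathcal H$ be the Hilbert space with norm $\||d_i|^{1/2}\widehat\phi\,\|$. Any nonreal $k$ in place of $i$ gives an equivalent norm. By Cwikel's inequality, $\mathcal H\subset L^4$ and $\LL_k-u:\mathcal H\to\mathcal H^*$ is Fredholm of index zero. By cyclicity, $\Delta_u(k)=\det_3(I-G_ku)$ on $\mathcal H$, and this is jointly analytic in $(k,u)$.

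We first prove the following claim.

\emph{If $u\in C_c^\infty$, $k\notin\R$, $0\ne\phi\in\mathcal H$ and $\LL_k\phi=u\phi$, then $\phi(\cdot,y)\neq0$ almost everywhere, for all large $y$.}

Let $g=u\phi$ be supported in $|y|<L$, and take the Fourier transform in $x$ only. Then
$$
\widehat\phi(\xi,y)=\mp i\int e^{i(y-y')(\xi^2+2k\xi)}\,\widehat g(\xi,y')\,dy' .
$$
The integral is over $y'<y$ if $\xi\im k>0$, and over $y'>y$ otherwise. The function
$$
\gamma(\xi)=\int_\R e^{-iy'(\xi^2+2k\xi)}\,\widehat g(\xi,y')\,dy'
$$
is entire. If $\gamma\not\equiv0$, then for $y>L$ the function $\widehat\phi(\cdot,y)$ is nonzero and decays exponentially. So $\phi(\cdot,y)$ is real analytic and nonzero, as claimed.

If $\gamma\equiv0$, then $\widehat\phi(\xi,\cdot)$ is supported in $[-L,L]$. For compactly supported $h$, $a\in\C$ and $\lambda>0$, integration by parts gives
$$
2\lambda\int|e^{\lambda y^2}h|^2\,dy\le\int|e^{\lambda y^2}(h'-ah)|^2\,dy .
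$$
Integrating in $\xi$, we get $2\lambda\|e^{\lambda y^2}\phi\|^2\le\|e^{\lambda y^2}u\phi\|^2<\infty$. For large $\lambda$ this forces $\phi=0$. The claim is proved.

Now let $\Gamma\subset\C_+$ be compact. By Hurwitz's theorem, the set of $u\in\E$ whose zeros in $\Gamma$ are all simple is open. By Baire's theorem it suffices to show that this set meets every ball $\mathcal O\subset\E$.

After shrinking $\mathcal O$, there is a disc which contains $\Gamma$, is relatively compact in $\C_+$, and has no zero of $\Delta_u$ on its boundary for $u\in\mathcal O$. The total multiplicity of the zeros in the disc is then constant. Choose $u_1\in\mathcal O$ for which the number of distinct zeros in the disc is largest. For $u$ near $u_1$ no zero can split. Each zero therefore continues as a zero $k(u)$ of constant multiplicity $n$. The function $k(u)$ is smooth, because it is a simple zero of $\p_k^{n-1}\Delta_u$. We have to show that $n=1$.

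The dimension of $\ker(\LL_{k(u)}-u)$ is upper semicontinuous in $u$. Hence it takes its minimal value $d\ge1$ on an open set. Pick $u_2$ in this set belonging to $\p_xC_c^\infty$, which is dense in $\E$, and let $k_2=k(u_2)$.

Near $(k_2,u_2)$, the Lyapunov--Schmidt reduction writes $\Delta_u(k)$ as a nonvanishing factor times $\det N(k,u)$. Here $N$ is an analytic $d\times d$ matrix whose kernel has the same dimension as that of $\LL_k-u$. So $N(k(u),u)=0$ for all $u$ near $u_2$. Differentiating this relation at $u_2$ in a direction $h\in\E$, we get
$$
\int h\,\phi\,\overline\psi\,dz=\big(k'(u_2)h\big)\,\langle\p_kN\,\phi,\psi\rangle
$$
for all $\phi\in\ker(\LL_{k_2}-u_2)$ and $\psi\in\ker(\LL_{\overline{k_2}}-u_2)$.

By the claim, $\phi\overline\psi\not\equiv0$ when $\phi$ and $\psi$ are nonzero. Hence the form $\langle\p_kN\,\phi,\psi\rangle$ does not vanish on any pair of nonzero vectors. This is possible only if $d=1$ and $\p_kN\ne0$. Thus $n=1$, which completes the proof of Theorem \ref{th.2}.

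\step{Proof of Corollary \ref{cor.1}}

Apply Theorem \ref{th.1} to $U$. It shows that the zeros of $\Delta_{U(0)}$ are exactly $k_1,\dots,k_N$ and that they are simple. By conservation of mass, $\|U(0)\|^2=16\pi\sum_j\im k_j$.

The determinant depends continuously on the datum in $L^2$. So for small $\delta$ the function $\Delta_{u_0}$ has simple zeros $k_1',\dots,k_N'$, and $k_j'\to k_j$ as $\delta\to0$. In particular
$$
\gamma=\|u_0\|^2-16\pi\sum_{j=1}^N\im k_j'\longrightarrow0\qquad\text{as }\delta\to0 .
$$
By \eqref{LT}, any other zero $k$ satisfies $16\pi\im k\le\gamma$. Hence $V(k)\notin\Pi_\epsilon$ when $\delta$ is small. Now \eqref{res} gives $\|h(t)\|_{L^2(t\,\Pi_\epsilon)}\to0$. Finally, \eqref{one} and conservation of mass give $\|h(t)\|^2\to\gamma$, which is at most $\epsilon^2$ for small $\delta$. \qed

\end{document}
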